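\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\tD}{\widetilde D}
\newcommand{\T}{\mathsf{T}}
\newcommand{\hk}{\mathsf{p}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}[1]{\langle #1\rangle}

\begin{document}

\title{Optimal strong convergence rates for explicit numerical approximation methods for the Kardar--Parisi--Zhang equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every symmetric, order preserving and consistent explicit nearest-neighbour scheme with mesh size $1/N$ approximates the Kardar--Parisi--Zhang (KPZ) equation on the real line with an error of at most $C(1+t)N^{-1/2+\iota}$. The bound holds in every $L^p$, for every $\iota>0$ and for all times $t\le N$. No method that uses the same information about the noise can beat the rate $1/2$. Since the bound is linear in time, it also shows that the corresponding lattice growth models, which need not be integrable or convex, have Tracy--Widom fluctuations after $n$ steps if the noise strength is $n^{-\alpha}$ with $2/11<\alpha<1/4$.
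\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

This article deals with the strong numerical approximation of stochastic evolution equations whose nonlinearities are neither globally Lipschitz continuous nor globally monotone. Superlinear growth can make the explicit Euler method diverge (Hutzenthaler et al.~\cite{HJK11}), and taming or stopping the nonlinearity repairs this (see, e.g., \cite{HJK12}). For stochastic partial differential equations with globally monotone coefficients, Jentzen \& Pu\v{s}nik~\cite{JP} proved strong rates for a stopped scheme that is explicit and discrete in both space and time. Without global monotonicity, rates have been derived from exponential moment bounds (see, e.g., \cite{HJ20,HJLP}) and, for the Burgers equation with additive space-time white noise, from $L^1$-stability (Cui \& Sun~\cite{CS}). In all these works the nonlinearity can be evaluated along the solution. This is no longer so for the KPZ equation \cite{KPZ}
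\begin{equation}\label{eq:KPZ}
\partial_tH=\tfrac12\partial_x^2H+\tfrac12(\partial_xH)^2-\infty+\xi ,
\end{equation}
which Dause et al.~\cite{DFJS} name among the non-globally monotone models that call for techniques leading to optimal strong rates. The equation is understood through the Cole--Hopf transform (Bertini \& Giacomin~\cite{BG}) or through the solution theory of Hairer~\cite{Hai}. Discretizations of it are known to converge in probability or in distribution; see Gubinelli \& Perkowski~\cite{GP}, Cannizzaro \& Matetski~\cite{CM}, and Bruned \& Nadeem~\cite{BN}. Adhikari \& Chatterjee~\cite{AC} prove convergence in distribution for growth rules very close to ours and for general noise. Recently Gerencs\'er et al.~\cite{GHS} determined the sharp rate for the approximation of \eqref{eq:KPZ} by mollified noise, and they left discrete approximations open. Here we obtain the optimal rate, in all moments and over long times, for a general class of fully discrete schemes. We know of no earlier strong rate for a direct discretization of \eqref{eq:KPZ}.

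We use the following framework. Let $\xi$ be a space-time white noise on $[0,\infty)\times\R$, let $\Theta\ge1$, and let $\varphi\in C^\infty(\R)$ satisfy $\sup|\varphi^{(j)}|\le\Theta$ for $1\le j\le9$. Let $Z$ be the continuous mild It\^o solution of $\partial_tZ=\frac12\partial_x^2Z+Z\xi$ with $Z(0,\cdot)=e^\varphi$. It is strictly positive \cite{Mue}, and $H=\log Z$ is the Cole--Hopf solution of \eqref{eq:KPZ}. We call $\Psi\colon\R^2\to\R$ a \emph{growth rule} if
\begin{enumerate}
\item[(A1)] $\Psi(a,b)=\Psi(b,a)$, $\Psi(0,0)=0$, and $\Psi$ is of class $C^5$ near the origin;
\item[(A2)] $y+\Psi(y_+-y,\,y_--y)$ is non-decreasing in each of $y,y_+,y_-$;
\item[(A3)] $\nu:=\partial_1\Psi(0,0)\in(0,\frac12)$ and $\Psi(a,-a)=\nu a^2+o(a^2)$ as $a\to0$.
\end{enumerate}
Define $\theta$ by $\Psi(b,b)=2\nu(b+\theta b^2)+o(b^2)$, and put
\begin{equation}\label{eq:A}
\varsigma=\sqrt{1-2\nu},\qquad A=\frac{\varsigma+2\theta}{2\varsigma(1+\varsigma)} .
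\end{equation}
For a real number $N\ge1$ let $\tau=2\nu N^{-2}$. For $(t,x)\in\tau\mathbb N_0\times N^{-1}\Z$ let $\square_{t,x}=[t,t+\tau)\times[x,x+\frac1N)$ be the cell at $(t,x)$, let $Y^N(0,x)=\varphi(x)$, and let
\begin{equation}\label{eq:scheme}
\begin{split}
Y^N(t+\tau,x)&=Y^N(t,x)+N\xi(\square_{t,x})\\
&\quad+\Psi\big(Y^N(t,x+\tfrac1N)-Y^N(t,x),\;Y^N(t,x-\tfrac1N)-Y^N(t,x)\big).
\end{split}
\end{equation}
We extend $Y^N$ so that it is constant on cells. The usual finite difference schemes have this form once their nonlinearity is stopped at slopes of order $N$; see Section~\ref{sec:examples}.

\begin{theorem}\label{thm:intro}
For every growth rule $\Psi$ there is a number $B\in\R$, depending only on $\Psi$, such that the following holds.
\begin{enumerate}
\item[(i)] For all $p\ge1$ and $\iota>0$ there is $C=C(\Psi,\Theta,p,\iota)$ such that for all $N\ge1$ and $t\in[0,N]$,
\begin{equation}\label{eq:main}
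\Big\|\sup_{s\le t,\ |x|\le N}\big|Y^N(s,x)-(AN+B)s-H(s,x)\big|\Big\|_{L^p(\P)}\le C\,(1+t)\,N^{-1/2+\iota}.
\end{equation}
\item[(ii)] For all $t>0$ and $x\in\R$ there is $c>0$ such that, for all large $N$, every measurable function $\widehat H$ of the cell integrals $\xi(\square_{s,y})$ satisfies $\P(|H(t,x)-\widehat H|\ge cN^{-1/2})\ge\frac12$.
\end{enumerate}
\end{theorem}

The number $B$ is an absolutely convergent lattice sum, constructed in Lemma~\ref{lem:B}. Spatial increments of $Y^N$ involve neither $A$ nor $B$. Since $H(t,x)$ fluctuates on the scale $t^{1/3}$, the bound \eqref{eq:main} resolves these fluctuations up to times of nearly $N^{3/4}$. Together with the known long-time behaviour of \eqref{eq:KPZ}, this gives a universality statement.

\begin{corollary}\label{cor:intro}
Let $\Psi$ be a growth rule, let $\zeta_{k,j}$ be independent standard normal random variables, let $\alpha\in(\frac2{11},\frac14)$, and let $\beta=n^{-\alpha}$. Define $\mathsf Y_0=0$ and, for $j\in\Z$,
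\[
\mathsf Y_{k+1}(j)=\mathsf Y_k(j)+\Psi\big(\mathsf Y_k(j+1)-\mathsf Y_k(j),\,\mathsf Y_k(j-1)-\mathsf Y_k(j)\big)+\sqrt{2\nu}\,\beta\,\zeta_{k,j}.
\]
Then, as $n\to\infty$,
\[
\frac{\mathsf Y_n(0)-2\nu n\big(A\beta^2+(B-\frac1{24})\beta^4\big)}{\frac12(2\nu n\beta^4)^{1/3}}
\]
converges in law to the Tracy--Widom GOE distribution.
\end{corollary}

Corollary~\ref{cor:fp} below extends this to convergence to the KPZ fixed point. The value $\alpha=\frac14$ is the crossover scaling of \cite{AKQ,AC}, at which the limit is the KPZ equation itself (see also \cite{HQ}). For directed polymers, Tracy--Widom limits with $\alpha<\frac14$ are due to Krishnan \& Quastel~\cite{KQ} and Ransford~\cite{Ran}. Those works keep the polymer rule and vary the law of the noise, whereas we keep Gaussian noise and vary the rule. We prove nothing for $\alpha\le\frac2{11}$.

The proof uses no exponential moments and no solution theory for singular equations. By (A2) the scheme does not increase supremum distances. It therefore suffices to find a function that solves \eqref{eq:scheme} up to a residual which is small \emph{in the supremum norm}. We build it at the length scale $N^{-\eps}$, where the nonlinearity is weak. It is a perturbation expansion of order about $1/\eps$ around a smooth large-scale field $u$, and the same $u$ serves two different schemes. Section~\ref{sec:moments} contains moment bounds for the terms of this expansion. Section~\ref{sec:bootstrap} bounds the gradient of $u$ over long times. Section~\ref{sec:error} compares two schemes up to a deterministic function of time, and Section~\ref{sec:constants} identifies that function. Section~\ref{sec:rates} completes the proof of Theorem~\ref{thm:intro}, and Section~\ref{sec:examples} gives examples and proves Corollary~\ref{cor:intro}.

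Several ingredients have precedents. Deducing convergence from order preservation and consistency goes back to Crandall \& Lions~\cite{CL} and Barles \& Souganidis~\cite{BS}, and was applied to deterministic growth models by Chatterjee \& Souganidis~\cite{ChS}. Testing a stable scheme on a corrected function is an idea of Strang~\cite{Str}. Expanding around a large-scale field is the principle of the renormalization group approach of Kupiainen~\cite{Kup} and Duch~\cite{Duch}. Lemma~\ref{lem:count} is a form of Weinberg's power counting theorem \cite{Wei}. Lemma~\ref{lem:lip} is a viscous analogue of the logarithmic velocity bound of Khanin et al.~\cite{KKS}.

\subsection{Notation}

For $z=(t,x)$ we put $|z|=|t|^{1/2}+|x|$, so that space-time has dimension $3$. We write $\hk_t$ for the centred Gaussian density with variance $t$, $\cL=\partial_t-\frac12\partial_x^2$, and $\|\cdot\|_p$ for the norm of $L^p(\P)$. A kernel $k$ acts by $kf(z)=\int k(z,z')f(z')\,dz'$, where $z'$ ranges over non-negative times. The norm $\|v\|_{C^4}$ is the largest supremum of a space-time derivative of $v$ of order at most $4$. The constants in $\lesssim$ and $O(\cdot)$, and the constants $c,C>0$, may depend on the growth rules and on $\Theta$, $p$ and $\eps$, but not on $N$ or on the space-time point. The symbol $\lessapprox$ allows in addition a fixed power of $\log N$.

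\subsection{Setting}\label{sec:setting}

Sections~\ref{sec:moments}--\ref{sec:constants} compare two schemes. Fix $\eps\in(0,\frac1{10})$ and growth rules $\Psi_0,\Psi_1$ with the same $\nu$. Let $N$ be large and let $N_0,N_1\in\{N,2N\}$. For $i\in\{0,1\}$ let $Y_i$ be the scheme with rule $\Psi_i$ and mesh size $1/N_i$. We may assume $\varphi(0)=0$.

The values $Y_i(t,x)$ with $t,|x|\le N$ depend on the data only in a region $|x|\le CN^2$. We may therefore assume that $\xi$ and $\varphi$ are periodic in space, with period $\lceil N^4\rceil/N$. For $\varphi$ this is achieved by a cutoff at scale $N^3$, which changes $\Theta$ by a constant factor. Distances in space are measured on the resulting circle, and kernels are periodized.

Put
\[
M=N^\eps,\qquad\lambda=M^{-1/2},\qquad h=M/N,\qquad h_i=M/N_i,\qquad\tau_i=2\nu h_i^2 .
\]
We pass to the rescaled fields $\widehat Y_i(t,x)=\lambda^{-1}Y_i(t/M^2,x/M)$. The rescaled white noise is again denoted by $\xi$. The rescaled initial value $\widehat\varphi$ has derivatives of orders $1,\dots,9$ of size $O(1)$. The index $i$ is dropped from operators when it is clear from the context. Let $[z]=([t],[x])$ be the grid point of the cell containing $z$, and let $\Pi$ denote averaging over cells. With $f_\pm=f(\cdot\pm h_i)$ define
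\begin{gather*}
Df=\frac{f_+-f_-}{2h_i},\qquad \tD f=\frac{f_++f_--2f}{2h_i},\qquad Qf=f+\nu(f_++f_--2f),\\
L_if(t,\cdot)=\frac{f(t+\tau_i,\cdot)-Qf(t,\cdot)}{\tau_i}.
\end{gather*}
Then \eqref{eq:scheme} becomes
\begin{equation}\label{eq:rescaled}
L_i\widehat Y_i=G_i(D\widehat Y_i,\tD\widehat Y_i)+\Pi\xi,\qquad
G_i(a,b)=\frac{\Psi_i(\lambda h_i(b+a),\lambda h_i(b-a))-2\nu\lambda h_ib}{\lambda\tau_i}.
\end{equation}
By (A1) and (A3), as long as $\lambda h(|a|+|b|)$ is small,
\begin{equation}\label{eq:taylor}
G_i(a,b)=\sum_{j=2}^4\lambda^{j-1}h_i^{j-2}q_{i,j}(a,b)+O\big(\lambda^4h^3(|a|+|b|)^5\big).
\end{equation}
Here $q_{i,j}$ is a homogeneous polynomial of degree $j$ that is even in $a$ and depends only on $\Psi_i$. In particular $q_{i,2}(a,b)=\frac12a^2+\theta_ib^2$.

\section{Strong a priori moment bounds for local expansions}\label{sec:moments}

In this section we expand the scheme in powers of $\lambda$ around an arbitrary smooth field. The main result, Proposition~\ref{prop:trees}, shows that each term is the same for both schemes up to an error of order $h^{1/2}$.

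\subsection{Setting}\label{sec:setting2}

We work in the setting of Section~\ref{sec:setting}. Fix a smooth function $\chi\colon\R\to[0,1]$ with $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on $[1,\infty)$. Let $Q^n(j)$ be the $n$-step transition probability of the random walk on $\Z$ that jumps by $\pm1$ with probability $\nu$ each. For $z=(t,x)$ and $z'=(t',x')$ put $n=([t]-[t'])/\tau_i-1$ and
\[
P_i(z,z')=\mathbf 1_{\{n\ge0\}}\,h_i^{-1}Q^n\big(([x]-[x'])/h_i\big),\qquad K_i(z,z')=\chi(n\tau_i)P_i(z,z').
\]
Difference operators act on the first variable of a kernel. A direct computation gives
\begin{equation}\label{eq:LK}
L_iK_if=\Pi f-\rho_if,\qquad\rho_i(z,z')=\frac{\chi(n\tau_i)-\chi((n+1)\tau_i)}{\tau_i}\,QP_i(z,z').
\end{equation}
The continuum version of $\rho_i$ is the smooth kernel $\rho(z,z')=-\chi'(t-t')\hk_{t-t'}(x-x')$. It vanishes unless $t-t'\in[\frac12,1]$, and $\rho1=1$ at times $t\ge1$.

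Given a function $u$, put $\Phi_i^{(0)}(z)=u([z])+K_i\xi(z)$. For $n\ge1$ let $F_i^{(n)}$ be the coefficient of $\lambda^n$ in
\[
\sum_{j=2}^4\lambda^{j-1}h_i^{j-2}q_{i,j}\Big(\sum_{l\ge0}\lambda^lD\Phi_i^{(l)},\ \sum_{l\ge0}\lambda^l\tD\Phi_i^{(l)}\Big),
\]
which involves only $l<n$. Then set
\[
\mathring F_i^{(n)}=F_i^{(n)}-e_{i,n},\qquad\Phi_i^{(n)}=K_i\mathring F_i^{(n)} .
\]
Here $e_{i,n}$ is the expectation of $F_i^{(n)}$ for $u=0$ if $n\in\{1,3\}$, and $e_{i,n}=0$ otherwise. The functions $e_{i,n}$ depend only on time, so they do not affect $D\Phi_i^{(n)}$ or $\tD\Phi_i^{(n)}$. They are constant for $t\ge4$.

The function $u$ enters $F_i^{(n)}$ only through $v=\partial_xu$. Indeed, writing $v_y=v([t],[x]+y)$,
\begin{equation}\label{eq:leaf}
Du([z])=\frac1{2h_i}\int_0^{h_i}(v_y+v_{-y})\,dy,\qquad\tD u([z])=\frac1{2h_i}\int_0^{h_i}(v_y-v_{-y})\,dy .
\end{equation}
We use these formulas to define $\mathring F_i^{(n)}[v]$ for every continuous $v$.

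Iterating the definitions writes $F_i^{(n)}$ as a finite linear combination of \emph{trees}. Each vertex of a tree has $j\in\{2,3,4\}$ \emph{slots}. Each slot has a type $\nabla\in\{D,\tD\}$, and at each vertex an even number of slots have type $D$. A slot holds a \emph{field leaf}, a \emph{noise leaf}, or another tree $\T'$. In the three cases it contributes the factor $\nabla u$, $\nabla K_i\xi$, or $\nabla K_i\T'_i$. The value $\T_i$ of a tree $\T$ is $h_i^{j-2}$ times the product of the factors at its top vertex.

The \emph{order} of a tree is the sum of $j-1$ over its vertices. The trees in $F_i^{(n)}$ have order $n$ and $n+1$ leaves. A tree is \emph{pure} if every vertex has two slots, both of type $D$. Pure trees have the same coefficient for both schemes. We allow different functions $v_1,\dots,v_l$ at the $l$ field leaves. We write $\mathring\T_i=\T_i-\E\T_i$ if $l=0$ and the order is $1$ or $3$, and $\mathring\T_i=\T_i$ otherwise.

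\subsection{Kernel estimates and power counting}

Let $d(z)=\min\{1,h+|z|\}$ and $g_a(z)=d(z)^{-a}e^{-c|z|}$, where $c>0$ may decrease from line to line. We say that a kernel $k$
\begin{itemize}
\item has \emph{order} $a$ if $|k(y,z)|\lessapprox g_a(y-z)$;
\item is \emph{small of order} $a$ if $|k(y,z)|\lessapprox h^{1/2}g_{a+1/2}(y-z)$;
\item is \emph{regular of order} $a$ if it has order $a$ and
\[
|k(y,z)-k(y,z')|\lessapprox d(z-z')^{1/2}\big(g_{a+1/2}(y-z)+g_{a+1/2}(y-z')\big).
\]
\end{itemize}
Since $d\ge h$, a small kernel of order $a$ is regular of order $a$. We will use the elementary convolution bounds
\begin{equation}\label{eq:conv}
g_a*g_b\lessapprox g_{a+b-3}\quad(a,b<3<a+b),\qquad g_a*g_3\lessapprox g_a\quad(0\le a<3).
\end{equation}

\begin{lemma}\label{lem:kernels}
In the setting of Section~\ref{sec:setting2}, the kernels $K_i$, $\rho_i$ and all derivatives of $\rho$ are regular of order $1$, and $DK_i$ is regular of order $2$. The kernels $K_0-K_1$ and $\rho-\rho_i$ are small of order $1$. The kernels $DK_0-DK_1$ and $\tD K_i$ are small of order $2$.
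\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:kernels}]
The symbol $\omega(\zeta)=1-2\nu(1-\cos\zeta)$ of $Q$ satisfies $|\omega(\zeta+\mathrm i\eta)|\le e^{-c\zeta^2+C\eta^2}$ for $|\zeta|\le\pi$ and $|\eta|\le1$, because $0<\nu<\frac12$. Fourier inversion, with the contour shifted by $(1+n)^{-1/2}$, shows that every $l$-fold difference in $j$ obeys
\begin{equation}\label{eq:heat}
|\nabla^lQ^n(j)|\lesssim(1+n)^{-(1+l)/2}e^{-c|j|/\sqrt{1+n}} .
\end{equation}
Expanding $\omega$ at $0$ gives the local limit estimates
\begin{equation}\label{eq:llt}
|Q^n(j)-\hk_{2\nu n}(j)|\lesssim n^{-3/2},\qquad\big|\tfrac12(Q^n(j+1)-Q^n(j-1))-\hk'_{2\nu n}(j)\big|\lesssim n^{-2}.
\end{equation}

Let $s=t-t'$ and $K^*(z,z')=\chi(s)(1-\chi(s/h^2))\hk_s(x-x')$. The kernel $\partial_t^j\partial_x^lK^*$ has order $1+2j+l$. Hence $K^*$ and $\partial_xK^*$ are regular of orders $1$ and $2$. Indeed, the required inequality follows from the size bound if $d(z-z')$ exceeds a fixed fraction of $d(y-z)$, and from the mean value theorem otherwise. The same argument applies to the derivatives of $\rho$.

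Let $l\in\{0,1\}$. For $s\le4h^2$ both $D^lK_i$ and $\partial_x^lK^*$ are $O(h^{-1-l}e^{-c|x-x'|/h})$. For $4h^2\le s\le2$ their difference is $O(s^{-(1+l)/2}e^{-c|x-x'|/\sqrt s})$ by \eqref{eq:heat}, and it is $O(hs^{-(2+l)/2})$ by \eqref{eq:llt}. Taking the geometric mean shows that $D^lK_i-\partial_x^lK^*$ is small of order $1+l$. The kernel $\tD K_i$ obeys the same bounds with $l=1$, and $\rho_i-\rho$ obeys them with $l=0$. All claims follow.
\end{proof}

\begin{lemma}\label{lem:count}
Consider a finite connected multigraph with weights $a_e\ge0$ on its edges and $w_{\mathsf v}\ge0$ on its vertices. Suppose that every connected subgraph $\cG$, with $|\cG|$ vertices, satisfies
\[
\deg\cG:=3(|\cG|-1)+\sum_{\mathsf v\in\cG}w_{\mathsf v}-\sum_{e\in\cG}a_e\ge0 .
\]
Assign a space-time point to each vertex, and let $z_e$ be the difference of the endpoints of $e$. Then the integral of $h^{\sum w_{\mathsf v}}\prod_eg_{a_e}(z_e)$ over all vertices but one is $\lessapprox1$.
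\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Fix the points. Let $\mathrm{rk}(r)$ be the number of vertices minus the number of components of the graph formed by the edges with $d(z_e)<r$. Summing the hypothesis over these components gives
\[
\sum_ea_e\log\frac1{d(z_e)}=\int_h^1\sum_{e:\,d(z_e)<r}a_e\,\frac{dr}r\le\int_h^1\Big(3\,\mathrm{rk}(r)+\sum w_{\mathsf v}\Big)\frac{dr}r .
\]
A minimal spanning tree $\mathcal T$ for the lengths $d(z_e)$ has exactly $\mathrm{rk}(r)$ edges shorter than $r$. So the integrand is at most $\prod_{e\in\mathcal T}g_3(z_e)$. We sum over the finitely many spanning trees and integrate from the leaves inwards, using $\int g_3\lesssim\log(1/h)$.
\end{proof}

\subsection{Strong a priori moment bounds for trees}

For a space-time point $y$ and a small constant $c_*>0$, put
\[
\|v\|_y=\sup_ze^{-c_*|z-y|}\big(|v|+|\partial_tv|+|\partial_xv|\big)(z).
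\]

\begin{proposition}\label{prop:trees}
In the setting of Section~\ref{sec:setting2}, let $\T$ be a tree whose field leaves carry deterministic functions $v_1,\dots,v_l$. Let $c_*$ be small enough, depending on $\T$, and let $V=\prod_j\|v_j\|_y$. Then the following holds for all $p<\infty$ and $i,i'\in\{0,1\}$.
\begin{enumerate}
\item[(i)] If $k$ has order $2$, then $\|k\mathring\T_i(y)\|_p\lessapprox V$.
\item[(ii)] If $k$ is regular of order $1$ and $\T$ is not pure, then $\|k\mathring\T_i(y)\|_p\lessapprox h^{1/2}V$.
\item[(iii)] If $k,k'$ are regular of order $1$, $k-k'$ is small of order $1$, and $\T$ is pure, then $\|k\mathring\T_i(y)-k'\mathring\T_{i'}(y)\|_p\lessapprox h^{1/2}V$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:trees}]
The random variables are polynomials of bounded degree in $\xi$. By Gaussian hypercontractivity it suffices to treat $p=2$.

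\emph{Step 1: diagrams.} Wick's formula writes the second moment as a finite sum over the pairings of the noise leaves of two copies of $\T$. Each pairing gives a connected graph as follows. The two top vertices are joined to a \emph{root}, fixed at $y$, by edges that carry $k$. Each pair of noise leaves is merged into a \emph{noise vertex}. A slot of type $\nabla$ that holds a subtree or a noise leaf is an edge that carries $\nabla K$. All vertices except the root are integrated. In case (iii), each copy contributes the difference of its two integrands.

Call a subtree \emph{closed} if it has no field leaves and its noise leaves are paired among themselves. By translation invariance, a closed subtree integrates to a function of time only. If it is a proper subtree, this function is annihilated by the $DK$ or $\tD K$ above it. If it is a whole copy of order $1$ or $3$, the pairing is removed by the centring. We may therefore assume that there is no closed subtree of order $1$ or $3$.

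\emph{Step 2: blocks.} Let $C^{\nabla\nabla'}(z,z')=\int\nabla K(z,w)\nabla'K(z',w)\,dw$. By Lemma~\ref{lem:kernels} and \eqref{eq:conv}, this kernel has order $1$, and it is small of order $1$ if $\nabla$ or $\nabla'$ equals $\tD$. Also $C_0^{DD}-C_1^{DD}$ is small of order $1$. As a function of $[x]-[x']$, the kernel $C^{\nabla\nabla'}$ is even if $\nabla=\nabla'$ and odd otherwise.

A \emph{block} is one of the following configurations:
\begin{enumerate}
\item[(I)] a vertex with three slots, two of which hold noise leaves that are paired with each other;
\item[(II)] a vertex $z$ with two slots, which hold a two-slot vertex $z'$ and a noise leaf paired with a noise leaf of $z'$.
\end{enumerate}
A block has exactly one remaining slot, its \emph{exit}. Distinct blocks are disjoint. We integrate out the noise vertex of each block and, in case (II), also the vertex $z$. The block then becomes a vertex with one slot, and the kernel $\mathsf k$ on the edge above it is replaced by
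\[
\mathsf k^\sharp(\cdot,z)=\mathsf k(\cdot,z)\,h_iC^{\nabla\nabla'}(z,z)\quad\text{in case (I)},\qquad
\mathsf k^\sharp(\cdot,z')=\int\mathsf k(\cdot,z)S(z,z')\,dz\quad\text{in case (II)}.
\]
In case (I), $\nabla$ and $\nabla'$ are the types of the paired slots. In case (II), $S=\nabla K\cdot C^{\nabla\nabla'}$, where $\nabla$ and $\nabla'$ are the types of the slots of $z$ and of $z'$. The factor $h_iC^{\nabla\nabla'}(z,z)$ is $\lessapprox1$, and $S$ has order $3$. By \eqref{eq:conv}, $\mathsf k^\sharp$ has the same order as $\mathsf k$, and it is small if $\mathsf k$ is small.

Suppose now that the exit has type $D$. In case (I) the paired slots then have different types, so $\mathsf k^\sharp=0$. In case (II) we have $\nabla'=D$, so $S$ is odd in space and $\int S(z,z')\,dz=0$. Let $\mathsf k$ be regular of order $a\le2$, and let $S'$ be small of order $3$ with $\int S'(z,z')\,dz=0$. Then \eqref{eq:conv} gives
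\begin{equation}\label{eq:transfer}
\Big|\int\mathsf k(y',z)S'(z,z')\,dz\Big|=\Big|\int\big(\mathsf k(y',z)-\mathsf k(y',z')\big)S'(z,z')\,dz\Big|\lessapprox h^{1/2}g_{a+1/2}(y'-z').
\end{equation}
If $\nabla=\tD$, we apply this with $S'=S$ and find that $\mathsf k^\sharp$ is small. If $\nabla=D$, we apply it with $S'=S_i-S_{i'}$. We find that the difference of the two kernels $\mathsf k^\sharp$ in case (iii) is small.

\emph{Step 3: marks.} From now on we take absolute values. By \eqref{eq:leaf}, a field leaf at $z$ is $O(\|v\|_ye^{c_*|z-y|})$. It gains a factor $h$ if its slot has type $\tD$, and the difference of its values in the two schemes gains the same factor. The exponentials are absorbed by the decay of the kernels along the path from $z$ to the root.

We give weight $a_e=2$ to all edges, except that the two root edges have weight $1$ in cases (ii) and (iii). A vertex with $j\ge2$ slots has weight $w=j-2$, which accounts for its factor $h_i^{j-2}$. All other vertices have weight $0$.

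In cases (ii) and (iii) we extract a factor $h^{1/2}$ from each copy. In case (iii) we telescope the difference, so that one edge is small or one field leaf is $O(h)$. In case (ii) the tree has a vertex with four slots or a slot of type $\tD$, since a vertex with three slots always has such a slot. By Step 2, the contracted copy then has a vertex with four slots, a small edge, or a field leaf of size $O(h)$.

Extracting $h^{1/2}$ thus costs at most one \emph{mark} per copy. A mark either raises the weight of an edge by $\frac12$ or lowers the weight of a four-slot vertex by $\frac12$. It remains to verify the hypothesis of Lemma~\ref{lem:count}.

\emph{Step 4: power counting.} Removing from $\cG$ a noise vertex that has only one edge in $\cG$ lowers $\deg\cG$. So we may assume that every noise vertex of $\cG$ has both of its edges in $\cG$. We first ignore the marks and suppose that $\cG$ does not contain the root.

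Let $\cG$ have $q$ noise vertices and $n\ge1$ other vertices. Suppose that the latter form $\kappa$ components after deletion of the noise vertices, and that $r$ of their slots are not edges of $\cG$. Let $o$ be their total order, where a one-slot vertex has order $2$. Counting slots gives $\sum j_{\mathsf v}=(n-\kappa)+2q+r$. Hence
\begin{equation}\label{eq:deg}
\deg\cG=3(n+q-1)+\sum w_{\mathsf v}-2(n-\kappa)-4q=\frac{o+r+3\kappa}2-3 .
\end{equation}
This is an integer, and the formula does not require $\cG$ to be connected. If $\kappa\ge2$, then $o\ge2$ and $\deg\cG\ge1$. If $\kappa=1$, then $\deg\cG\le0$ occurs only in the following cases.
\begin{itemize}
\item $(o,r)=(1,0)$ or $(3,0)$. Then $\cG$ is a closed subtree, which Step 1 excludes.
\item $(o,r)=(1,2)$. Then $\cG$ is a single two-slot vertex.
\item $(o,r)=(2,1)$. Then $\cG$ is a single one-slot vertex, or is a block, or contains a closed subtree of order $1$. Steps 1 and 2 exclude the last two possibilities.
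\end{itemize}
So either $\deg\cG\ge1$, or $\cG$ is a single vertex of degree $0$ that cannot carry a mark. Since there are at most two marks, the degree remains non-negative when they are included.

Finally, let $\cG$ consist of the root together with a non-empty graph $\cG'$, and let $a_0\in\{1,2\}$ be the weight of the root edges. If $\cG$ has one root edge, then $\deg\cG=\deg\cG'+3-a_0\ge1$. If it has both, then $\kappa\ge2$ for $\cG'$, and $\deg\cG\ge4-2a_0$. This bound is $0$ in case (i), where there are no marks, and it is $2$ in the other cases. Lemma~\ref{lem:count} now yields all three estimates.
\end{proof}

\begin{corollary}\label{cor:sup}
The estimates of Proposition~\ref{prop:trees} hold with $V=1$ if the supremum of the absolute value over all $v_1,\dots,v_l$ with $\|v_j\|_{C^4}\le1$ is taken inside the norm $\|\cdot\|_p$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:sup}]
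Take a smooth partition of unity by patches of unit size with centres $w$, and expand in a Fourier series on each patch. This writes $v=\sum_w\sum_{q\in\Z^2}c_{w,q}v_{w,q}$, where the functions $v_{w,q}$ are deterministic and do not depend on $v$. Moreover,
\[
|c_{w,q}|\lesssim(1+|q_1|+|q_2|)^{-4}\|v\|_{C^4},\qquad\|v_{w,q}\|_y\lesssim(1+|q_1|+|q_2|)\,e^{-c_*|w-y|}.
\]
The product of these two bounds is summable. Trees are multilinear in $v_1,\dots,v_l$, so the claim follows from Minkowski's inequality.
\end{proof}

\section{A priori gradient bounds based on a bootstrap-type argument}\label{sec:bootstrap}

The expansion of Section~\ref{sec:moments} is useful as long as $|\partial_xu|$ is much smaller than $1/\lambda$. In this section we define the large-scale field $u$ and prove such a bound for polynomially long times; see Lemma~\ref{lem:boot}.

\subsection{Setting}\label{sec:setting3}

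We work in the setting of Section~\ref{sec:setting2}. Put
\[
m=\lceil18/\eps\rceil,\quad R=\lambda^{-2/3},\quad\Lambda=\lambda^{-1/6},\quad T_*=M^2N+1,\quad\cF_i[v]=\sum_{n=1}^m\lambda^n\mathring F_i^{(n)}[v].
\]
Let $u$ be the solution of
\begin{equation}\label{eq:u}
\cL u=\rho\big(\xi+\cF_0[\partial_xu]\big),\qquad u(0,\cdot)=\widehat\varphi .
\end{equation}
The right-hand side at time $t$ is smooth and involves $u$ only up to time $t-\frac12$. So \eqref{eq:u} is solved globally, in steps of length $\frac12$.

Fix $C_0$ such that every function $v$ on a strip $0\le t\le t_0$ with $t_0\ge\frac12$ extends to all times with $C^4$-norm at most $C_0\|v\|_{C^4}$. Let $\Omega_*$ be the event that the following bounds hold on $[0,T_*]$, for both $i$ and for all $v$ with $\|v\|_{C^4}\le C_0R$:
\begin{align}
\big|\partial_t^j\partial_x^l\rho\big(\xi+\cF_0[v]-\tfrac\lambda2v^2\big)\big|&\le\Lambda&&(j+l\le8),\label{eq:G1}\\
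\big|\rho(\xi+\cF_0[v])-\rho_i(\xi+\cF_i[v])\big|&\le\Lambda Rh^{1/2}&&\text{(at the points of grid $i$)},\label{eq:G2}\\
\big|K_0(\xi+\cF_0[v])-K_1(\xi+\cF_1[v])\big|&\le\Lambda Rh^{1/2},\label{eq:G3}\\
\big|D\Phi_i^{(n)}[v]\big|+\big|\tD\Phi_i^{(n)}[v]\big|&\le\Lambda R^{n+1}h^{-1/2}&&(0\le n\le m).\label{eq:G4}
\end{align}

\subsection{A priori bounds on an event of high probability}

\begin{lemma}\label{lem:good}
In the setting of Section~\ref{sec:setting3}, for every $q>0$ there is $C_q$ such that $\P(\Omega_*^c)\le C_qN^{-q}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
We claim that at each fixed point the supremum over $v$ of each left-hand side has $L^p$-norm $\lessapprox\Lambda^{-1}$ times the right-hand side.

The terms linear in $\xi$ that come from $\Phi_i^{(0)}$, $\rho\xi$ and $\rho_i\xi$ are Gaussian. For them the claim follows from Lemma~\ref{lem:kernels}, together with $\int g_3\lessapprox1$ and $\int g_4\lesssim h^{-1}$. For trees we use Lemma~\ref{lem:kernels} and Corollary~\ref{cor:sup}. A tree of order $n$ with $l\le n+1$ field leaves comes with the factor $R^l$, and $\lambda^nR^l\le R$. This gives the claim for \eqref{eq:G2}--\eqref{eq:G4}. For \eqref{eq:G1}, note that $\lambda^nR^l\le1$ unless $(n,l)=(1,2)$. The trees with $(n,l)=(1,2)$ are deterministic and sum to $\frac12v^2+O(hR^2)$, and $\lambda hR^2\le1$.

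The left-hand sides of \eqref{eq:G2}--\eqref{eq:G4} have to be controlled at polynomially many points. For \eqref{eq:G1} we apply the pointwise estimate to all derivatives of order at most $10$ and use the Sobolev embedding on polynomially many unit squares. Since $\Lambda=N^{\eps/12}$, Markov's inequality with large $p$ proves the lemma.
\end{proof}

\subsection{A bootstrap-type argument for the large-scale field}

\begin{lemma}\label{lem:lip}
Let $b>0$ and $t\ge1$. Let $u$ be a smooth function, periodic in space, such that $|\cL u-\frac\lambda2(\partial_xu)^2|\le b$ on $[0,t]$ and $u(0,\cdot)$ is $\ell_0$-Lipschitz. Then there is $s\in(\frac12,1]$ such that $u(t-s,\cdot)$ is within supremum distance $b$ of a function with Lipschitz constant $\ell_0+C\log(2t)\sqrt{b/\lambda}$. The constant $C$ is absolute.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:lip}]
Let $\mathcal S_sf=\lambda^{-1}\log(\hk_s*e^{\lambda f})$ be the flow of the equation $\cL w=\frac\lambda2(\partial_xw)^2$. We first show that if $f$ is within distance $\delta$ of an $\ell$-Lipschitz function, then
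\begin{equation}\label{eq:smooth}
|\partial_x\mathcal S_sf|\le\ell+C\sqrt{\delta/(\lambda s)} .
\end{equation}
Substitute $y=x+\lambda\ell s+\sqrt s\,w$ in the convolution. This gives
\[
\partial_x\mathcal S_sf(x)=\ell+\frac1{\lambda\sqrt s}\int w\,\mu(dw),
\]
where $\mu$ is the probability measure with density proportional to $e^{-w^2/2+\psi(w)}$ and $\psi(w)=\lambda(f(y)-\ell y)$. We have $\psi(w)\le\psi(w')+2\lambda\delta$ whenever $w\ge w'$.

Comparing $w$ with $-w$ gives $\int w\,d\mu\le(1-e^{-2\lambda\delta})\int w_+\,d\mu$. Comparing with the negative half-line gives $\mu(w>r)\le e^{2\lambda\delta-r^2/2}$ for $r\ge0$, so $\int w_+\,d\mu\le C\sqrt{1+\lambda\delta}$. Hence $\int w\,d\mu\le C\sqrt{\lambda\delta}$. The lower bound in \eqref{eq:smooth} follows by reflection.

Now let $t_j=t(1-2^{-j})$, $f_0=u(0,\cdot)$, and $f_{j+1}=\mathcal S_{t_{j+1}-t_j}u(t_j,\cdot)$. By the comparison principle, $|u(t_j,\cdot)-f_j|\le bt2^{-j}$. By \eqref{eq:smooth}, the Lipschitz constant of $f_{j+1}$ exceeds that of $f_j$ by at most $C\sqrt{b/\lambda}$. We stop at the index $j$ for which $s=t2^{-j}$ lies in $(\frac12,1]$.
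\end{proof}

\begin{lemma}\label{lem:boot}
In the setting of Section~\ref{sec:setting3}, for large $N$ and on $\Omega_*$, we have $\|\partial_xu\|_{C^4}\le R$ on $[0,T_*]$. Moreover, the derivatives of $\cL u$ of order at most $8$ are $O(\lambda^{-1/3})$ there.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:boot}]
Let $v=\partial_xu$. The bound on $v$ holds on $[0,\frac12]$, where $\cL u=0$. Suppose that it holds on $[0,t_0]$. We prove it on $J=[0,\min\{t_0+\frac12,T_*\}]$.

Applying \eqref{eq:G1} to an extension of $v|_{[0,t_0]}$ shows that on $J$
\begin{equation}\label{eq:Lu}
\cL u=\tfrac\lambda2\rho(v^2)+O(\Lambda).
\end{equation}
It also shows that the derivatives of $\cL u$ of order at most $8$ are $O(\lambda R^2+\Lambda)=O(\lambda^{-1/3})$. Duhamel's formula then gives $|v|\le2R$ on $J$, and $|v|\lesssim\lambda^{-1/3}$ for $t\le1$.

Next we apply Duhamel's formula over the time span $s=\lambda^{-1/3}$, or from time $0$ if $t<s$. For $2\le l\le9$ this yields
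\[
|\partial_x^lu|\lesssim1+Rs^{-1/2}+\lambda^{-1/3}s^{1/2}\lesssim\lambda^{-1/2}.
\]
Using the equation to convert time derivatives, we see that all derivatives of $v$ of orders $1,\dots,4$ are $O(\lambda^{-1/2})$ on $J$. This is less than $R$ for large $N$.

It remains to bound $v$ itself. For $t\ge1$ we have $\rho(v^2)=v^2+O(R\lambda^{-1/2})$. For $t\le1$ both $\lambda v^2$ and $\lambda\rho(v^2)$ are $O(1)$. So \eqref{eq:Lu} gives $|\cL u-\frac\lambda2v^2|\lesssim\lambda^{-1/6}$ on $J$. For $t\ge1$ we apply Lemma~\ref{lem:lip}, followed by Duhamel's formula on $[t-s,t]$. The result is
\[
|v(t,\cdot)|\lesssim\lambda^{-7/12}\log N+\lambda^{-1/6}+\lambda^{-1/3}.
\]
Since $R=\lambda^{-8/12}$ and $\lambda=N^{-\eps/2}$, this is less than $R$ for large $N$. None of the constants depends on $t_0$, so the induction closes.
\end{proof}

\section{Strong error estimates for pairs of explicit schemes}\label{sec:error}

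In this section we show that the truncated expansion around $u$ solves each of the two schemes up to a small residual. We work in the setting of Section~\ref{sec:setting3} and put
\begin{equation}\label{eq:gamma}
\Gamma_i(t)=\int_0^{[t]}(\lambda e_{i,1}+\lambda^3e_{i,3})(s)\,ds,\qquad\gamma_i(t)=\lambda\Gamma_i(M^2t).
\end{equation}
These functions are deterministic and do not depend on $\varphi$.

\begin{proposition}\label{prop:pair}
For all $p<\infty$ and $t\in[0,N]$ we have, in the original variables,
\[
\Big\|\sup_{s\le t,\ |x|\le N}\big|Y_0(s,x)-Y_1(s,x)-\gamma_0(s)+\gamma_1(s)\big|\Big\|_p\lesssim(1+t)N^{3\eps-1/2}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:pair}]
We first argue on $\Omega_*$. By Lemma~\ref{lem:boot}, the bounds \eqref{eq:G2}--\eqref{eq:G4} apply to $v=\partial_xu$. Let
\[
W_i=\Gamma_i+\sum_{n=0}^m\lambda^n\Phi_i^{(n)}=\Gamma_i+u([\cdot])+K_i(\xi+\cF_i[v]).
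\]
Then $W_i=\widehat Y_i$ at time $0$. By \eqref{eq:LK}, at grid points we have $L_iW_i=G_i(DW_i,\tD W_i)+\Pi\xi+r_i$, where
\[
r_i=(L_iu-\cL u)+\big(\cL u-\rho_i(\xi+\cF_i[v])\big)+\Big(\sum_{n=1}^m\lambda^nF_i^{(n)}-G_i(DW_i,\tD W_i)\Big).
\]
The first term is $O(h^2R)$ by Taylor's formula and Lemma~\ref{lem:boot}. The second is at most $\Lambda Rh^{1/2}$ by \eqref{eq:u} and \eqref{eq:G2}.

For the third term, \eqref{eq:G4} gives $|DW_i|+|\tD W_i|\lesssim\Lambda Rh^{-1/2}$. So \eqref{eq:taylor} applies, and its remainder is $O(\lambda^4(\Lambda R)^5h^{1/2})=O(\Lambda h^{1/2})$. In the polynomial part of \eqref{eq:taylor}, the terms of order $n\le m$ in $\lambda$ sum to $\sum_{n\le m}\lambda^nF_i^{(n)}$. There are finitely many other terms. By \eqref{eq:G4}, a term of order $n>m$ is
\[
O\big(\lambda^nR^{n+1}\Lambda^4h^{-1}\big)=O\big(\lambda^{m/3}R\Lambda^4h^{-1}\big)=O(h),
\]
because $\lambda^{m/3}\le N^{-3}$. Altogether, $|r_i|\lesssim\lambda^{-1}h^{1/2}$ up to time $M^2N$.

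The update map $f\mapsto Qf+\tau_iG_i(Df,\tD f)$ preserves order by (A2), and it commutes with the addition of constants. Hence it does not increase supremum distances, and
\[
|\widehat Y_i-W_i|(t,\cdot)\lesssim t\,\lambda^{-1}h^{1/2}\qquad(t\le M^2N).
\]
The values of $u([\cdot])$ on the two grids differ by $O(hR)$. With \eqref{eq:G3} this gives
\[
|W_0-\Gamma_0-W_1+\Gamma_1|\lesssim\lambda^{-1}h^{1/2}.
\]
In the original variables, the supremum in the proposition is therefore $O((1+M^2t)h^{1/2})$ on $\Omega_*$. This is $O((1+t)N^{3\eps-1/2})$.

The non-expansion property also bounds $|Y_i|$ by $\sup|\varphi|$ plus the sum, over the time steps, of the largest noise term. So every moment of $\sup|Y_i|$ is bounded by a power of $N$. The same is true of $\gamma_i$. By Lemma~\ref{lem:good} and the Cauchy--Schwarz inequality, the contribution of $\Omega_*^c$ is $O(N^{-1})$.
\end{proof}

\section{Analysis of the renormalization constants}\label{sec:constants}

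In this section we compute $\gamma_0-\gamma_1$ in the two cases that we need. Both involve the \emph{polymer rule}
\[
\Psi_*(a,b)=\log(1-2\nu+\nu e^a+\nu e^b),
\]
which is a growth rule with $\theta=\varsigma^2/2$. We work in the setting of Section~\ref{sec:error}.

\subsection{Two growth rules on the same grid}

\begin{lemma}\label{lem:B}
Let $\Psi_0=\Psi$, $\Psi_1=\Psi_*$, and $N_0=N_1=N$. There is a number $B$, depending only on $\Psi$, such that for all $t\ge0$
\[
\big|\gamma_0(t)-\gamma_1(t)-\big((A-\tfrac12)N+B\big)t\big|\lesssim(1+t)N^{3\eps-1/2}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:B}]
Let $\sigma=\min\{1,h+\sqrt t\}$, where $t$ is rescaled time. We prove that
\begin{equation}\label{eq:e13}
e_{0,1}-e_{1,1}=\frac{A-\frac12}h+O(h^2\sigma^{-3}),\qquad e_{0,3}-e_{1,3}=B+O\big((h/\sigma)^{1/2}\big).
\end{equation}
Inserting these estimates into \eqref{eq:gamma} gives the lemma. The range of $K$ is much shorter than the period, so we may compute on the line.

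We have $e_{0,1}-e_{1,1}=(\theta-\varsigma^2/2)\,\E(\tD K\xi)^2$. By \eqref{eq:heat}, removing the cutoff $\chi$ and the restriction to non-negative times changes $\E(\tD K\xi)^2$ by $O(h^2\sigma^{-3})$. The resulting value is
\[
\frac1{2\pi h}\int_{-\pi}^\pi\frac{2\nu(1-\cos\zeta)^2}{1-\omega(\zeta)^2}\,d\zeta=\frac1{h\,\varsigma(1+\varsigma)} .
\]
In view of \eqref{eq:A}, this is the first half of \eqref{eq:e13}.

For the second half we measure space and time in grid steps, which leaves $e_{i,3}$ unchanged. We write $\lan z=1+|z|$ for $z\in\Z^2$. Pure trees cancel in $e_{0,3}-e_{1,3}$, and pairings with a closed proper subtree vanish. Each remaining pairing is a sum $\sum WI$ over the positions of all vertices except the top one. Here $I$ is a product of kernels $DP$ and $\tD P$. The weight $W\in[0,1]$ contains the cutoffs $\chi$ and the restriction to non-negative times. It depends only on the times of the vertices, and
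\[
1-W\lesssim(h/\sigma)^{1/2}\sum_e\lan{z_e}^{1/2}.
\]
It therefore suffices to show that $\sum|I|\lan{z_e}^{1/2}<\infty$ for every edge $e$. We may first modify $I$ by terms whose spatial sum vanishes at all fixed times. The number $B$ is then the linear combination of the sums $\sum I$ whose coefficients are those for $\Psi$ minus those for $\Psi_*$.

Say that a kernel has \emph{exponent} $a$ if it is $O(\lan\cdot^{-a})$. By \eqref{eq:heat}, $DP$ has exponent $2$ and $\tD P$ has exponent $\frac{11}4$. Summing out a noise vertex leaves a line of exponent $1$, or of exponent $\frac74$ if one of its two edges has type $\tD$. A line from a vertex to itself gives a finite factor, even in the presence of $\lan{z_e}^{1/2}$. In all other cases the factor $\lan{z_e}^{1/2}$ lowers one exponent by $\frac12$.

A sum over one free vertex converges if its total exponent exceeds $3$. A triangle with two free vertices and non-negative exponents converges if any two exponents sum to more than $3$ and all three sum to more than $6$. To see this, sum first over the shortest side. There are five shapes of trees of order $3$.
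\begin{enumerate}
\item[(a)] One vertex with four slots. There are only lines from this vertex to itself.
\item[(b)] A three-slot vertex above a two-slot vertex. The total exponent is at least $2+1+1-\frac12>3$.
\item[(c)] A two-slot vertex above a three-slot vertex. The lower vertex is a block of type (I). The term vanishes if the exit has type $D$. Otherwise the total exponent is at least $2+\frac74-\frac12>3$.
\item[(d)] A two-slot vertex above two two-slot vertices. This is a triangle with exponents $(2,2,2)$. Since the tree is not pure, at least one of them is raised by $\frac34$, and the sum converges.
\item[(e)] A chain $z_0,z_1,z_2$ of two-slot vertices, listed from the top. The sides $z_0z_1$, $z_1z_2$, $z_0z_2$ have exponents at least $(2,3,1)$. If $z_0$ or $z_2$ has slots of type $\tD$, the last exponent is $\frac74$, and the sum converges.
\end{enumerate}
It remains to treat case (e) when only $z_1$ has slots of type $\tD$. Then the side $z_1z_2$ has exponent $\frac92$, and it is odd in space at all fixed times. We may therefore replace $DP(z_0,z_1)$ by $DP(z_0,z_1)-DP(z_0,z_2)$. By \eqref{eq:heat}, this difference is
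\[
O\Big(\lan{z_1-z_2}^{3/4}\big(\lan{z_0-z_1}^{-11/4}+\lan{z_0-z_2}^{-11/4}\big)\Big).
\]
We obtain triangles with exponents $(\frac{11}4,\frac{15}4,1)$ and $(0,\frac{15}4,\frac{15}4)$. Both converge after any positive exponent has been lowered by $\frac12$. In the second triangle, a factor $\lan{z_0-z_1}^{1/2}$ is moved to the other two sides by the triangle inequality. This proves \eqref{eq:e13}.
\end{proof}

\subsection{The polymer rule on two grids}

Let $Y_*^N$ be the scheme \eqref{eq:scheme} with rule $\Psi_*$ on the real line. In the original variables put $Z^N=\exp(Y_*^N-\frac N2[t])$. The next lemma is the standard chaos argument for polymers in the intermediate disorder regime (cf.~\cite{AKQ}).

\begin{lemma}\label{lem:polymer}
For every $(t,x)$ we have $Z^N(t,x)\to Z(t,x)$ in $L^2(\P)$ as $N\to\infty$. If $\varphi=0$, then $\E Z^N=1$ and $\sup_N\sup_{t\le2}\|Z^N(t,0)\|_2<\infty$.
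\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:polymer}]
The scheme reads $Z^N(t+\tau,x)=(1+\eta_{t,x})QZ^N(t,x)$, where the variables $\eta_{t,x}=\exp(N\xi(\square_{t,x})-N\tau/2)-1$ are independent and centred. Iteration expands $Z^N$ into orthogonal terms, the $n$-th of which is multilinear of degree $n$ in the $\eta_{t,x}$. We use $\sup Q^k\lesssim(1+k)^{-1/2}$ and the exponential moments of the walk. They bound the second moment of the $n$-th term by $C^n/\Gamma(1+n/2)$, uniformly in $N$ and locally uniformly in $(t,x)$. This gives the second claim.

The difference $\eta_{t,x}-N\xi(\square_{t,x})$ is centred and has variance $O(N^{-2})$, whereas $N\xi(\square_{t,x})$ has variance $2\nu/N$. So replacing $\eta_{t,x}$ by $N\xi(\square_{t,x})$ changes the $n$-th term by $O(N^{-1/2})$ in $L^2(\P)$. After this replacement the term is a multiple Wiener integral. By \eqref{eq:heat} and \eqref{eq:llt}, its kernel converges in $L^2$ to the $n$-th chaos kernel of $Z(t,x)$.
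\end{proof}

\begin{lemma}\label{lem:two}
For all $p<\infty$, all large $N$, and $t\in[0,N]$,
\[
\Big\|\sup_{s\le t,\ |x|\le N}\big|\log Z^N(s,x)-\log Z^{2N}(s,x)\big|\Big\|_p\lesssim(1+t)N^{4\eps-1/2}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Apply Proposition~\ref{prop:pair} with $\Psi_0=\Psi_1=\Psi_*$, $N_0=N$, and $N_1=2N$. It gives the claimed bound for $\log Z^N-\log Z^{2N}-f$, where $f$ is a deterministic function of time that does not depend on $\varphi$. The $e_{i,n}$ are constant after rescaled time $4$. Hence $f(t+\tau)-f(t)$ is constant for $t\ge1$, where $\tau=2\nu N^{-2}$. It thus suffices to show that $|f|\lesssim\delta:=N^{4\eps-1/2}$ on $[0,2]$.

Take $\varphi=0$ and $t\le2$. By Markov's inequality, $|\log Z^N(t,0)-\log Z^{2N}(t,0)-f(t)|\le\delta$ outside an event of probability $O(N^{-2})$. Lemma~\ref{lem:polymer} and the Cauchy--Schwarz inequality give
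\[
1=\E Z^N(t,0)\le e^{f(t)+\delta}\,\E Z^{2N}(t,0)+O(N^{-1})=e^{f(t)+\delta}+O(N^{-1}).
\]
Exchanging the two grids gives the same inequality with $-f(t)$ in place of $f(t)$. Hence $|f(t)|\lesssim\delta$.
\end{proof}

\section{Strong convergence rates for fully discrete approximations of the KPZ equation}\label{sec:rates}

In this section we prove the two parts of Theorem~\ref{thm:intro}. We use the original variables and the framework of Section~\ref{sec:intro}.

\subsection{Upper error bounds}

\begin{proof}[Proof of Theorem~\ref{thm:intro}(i)]
Choose $\eps\in(0,\frac1{10})$ with $4\eps\le\iota$, and let $N$ be large. Apply Lemma~\ref{lem:two} with $N,2N,4N,\dots$ in place of $N$. The bounds are summable, so $\log Z^{2^jN}$ converges almost surely, uniformly on bounded sets. The limit is right-continuous in $(t,x)$. By Lemma~\ref{lem:polymer}, it agrees almost surely with the continuous function $H$ on a countable dense set, and hence everywhere. Summing the bounds gives
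\[
\Big\|\sup_{s\le t,\ |x|\le N}\big|Y_*^N(s,x)-\tfrac N2s-H(s,x)\big|\Big\|_p\lesssim(1+t)N^{4\eps-1/2}.
\]
Proposition~\ref{prop:pair} and Lemma~\ref{lem:B} give the same bound for $Y^N-Y_*^N-((A-\frac12)N+B)s$. Adding the two estimates proves \eqref{eq:main} for large $N$.

For $N$ in a bounded range, the left-hand side of \eqref{eq:main} is bounded. For $Y^N$ this follows from the non-expansion property, and for $H$ it follows by comparison with one large value of $N$.
\end{proof}

\subsection{Lower error bounds}

\begin{proof}[Proof of Theorem~\ref{thm:intro}(ii)]
Let $s=N^{-2}<t$. Put $V=\hk_s*Z(t-s,\cdot)(x)$ and $f(r,y)=\mathbf 1_{(t-s,t)}(r)\,\hk_{t-r}(x-y)$. The mild equation reads $Z(t,x)=V+\int fZ\,d\xi$. Since $\|f\|_{L^2}^2=O(1/N)$ and $Z$ is continuous in $L^2(\P)$, the stochastic integral equals $V\xi(f)+o(N^{-1/2})$ in $L^2(\P)$. Moreover, $V\to Z(t,x)>0$ in probability. Therefore
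\[
N^{1/2}\big(H(t,x)-\log V-\xi(f)\big)\to0\quad\text{in probability}.
\]

Write $f=f'+f''$, where $f'(r,\cdot)$ is the average of $f(r,\cdot)$ over the spatial cells. By scaling, $N\|f''\|_{L^2}^2$ is a positive, continuous and periodic function of $Nx$, so it is bounded below. The Gaussian variable $\xi(f'')$ is independent of the triple $(V,\xi(f'),\widehat H)$. Hence, for small $c$,
\[
\P\big(|\log V+\xi(f)-\widehat H|\le2cN^{-1/2}\big)\le\tfrac14 .
\]
The claim follows for large $N$.
\end{proof}

\section{Finite difference schemes and lattice growth models}\label{sec:examples}

We first give examples of growth rules. Let $\mathsf q(y)=y^2$ for $|y|\le1$ and $\mathsf q(y)=2|y|-1$ for $|y|>1$. Then
\[
\Psi(a,b)=\nu(a+b)+\nu\,\mathsf q\big(\tfrac{a-b}2\big)
\]
is a growth rule with $\theta=0$. It gives the explicit Euler method with central differences, in which the square of the slope is continued linearly beyond the value $N$.

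More generally, let $\Psi_{\mathrm{loc}}$ satisfy (A1) and (A3). Multiply $\Psi_{\mathrm{loc}}-\nu(a+b)$ by a symmetric smooth cutoff at a small scale $r$. The gradient of the product is $O(r)$, so adding $\nu(a+b)$ back yields a growth rule. This covers the explicit Euler method for the Sasamoto--Spohn discretization \cite{SS}, for which $\Psi_{\mathrm{loc}}=\nu(a+b)+\frac\nu3(a^2-ab+b^2)$.

The rule $\Psi(a,b)=\nu(a+b)+2\nu(1-\cos\frac{a-b}2)$ shows that convexity is not needed. Finally, the value of the coefficient of $a^2$ in (A3) is only a normalization. Any non-zero value is reduced to $\nu$ by multiplying the heights by a constant.

We now turn to long times and use the following result of Quastel \& Sarkar~\cite{QS}, Vir\'ag~\cite{Vir}, and Wu~\cite{Wu}. Let $f$ be continuous with at most linear growth. Let $H_T$ be the Cole--Hopf solution with initial value $\varphi_T(x)=T^{1/3}f(x/(2T^{2/3}))$. Then, as $T\to\infty$,
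\begin{equation}\label{eq:fp}
T^{-1/3}\big(H_T(2T,2T^{2/3}x)+T/12\big)\to\mathfrak h(1,x)
\end{equation}
in the sense of finite-dimensional distributions in $x$. Here $\mathfrak h$ is the KPZ fixed point of Matetski et al.~\cite{MQR} started from $f$. For $f=0$, the variable $2^{2/3}\mathfrak h(1,0)$ has the Tracy--Widom GOE law.

\begin{corollary}\label{cor:fp}
Let $\Psi$ be a growth rule, and let $f$ be smooth with bounded derivatives of orders $1,\dots,9$. Let $T=T_N\to\infty$ satisfy $T\le N^{3/4-\kappa}$ for some $\kappa>0$, and let $Y^N$ start from $\varphi_T$. Then, as $N\to\infty$,
\[
T^{-1/3}\Big(Y^N(2T,2T^{2/3}x)-2T\big(AN+B-\tfrac1{24}\big)\Big)\to\mathfrak h(1,x)
\]
in the sense of finite-dimensional distributions in $x$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:fp}]
The derivatives of $\varphi_T$ of orders $1,\dots,9$ are bounded uniformly in $T\ge1$. By Theorem~\ref{thm:intro}(i), the expression above differs from the left-hand side of \eqref{eq:fp} by $O(T^{2/3}N^{-1/2+\iota})$ in $L^1(\P)$. This tends to zero if $\iota<2\kappa/3$.
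\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro}]
Let $N=\beta^{-2}=n^{2\alpha}$ and $\varphi=0$. Then $\mathsf Y_n(0)$ has the law of $Y^N(2T,0)$ with $T=\nu n\beta^4=\nu n^{1-4\alpha}$. We have $T\to\infty$ because $\alpha<\frac14$. We have $T\le N^{3/4-\kappa}$ for some $\kappa>0$ because $\alpha>\frac2{11}$ is equivalent to $1-4\alpha<\frac32\alpha$. Now apply Corollary~\ref{cor:fp} with $f=0$, and note that $2^{-2/3}T^{1/3}=\frac12(2T)^{1/3}$.
\end{proof}

\end{document}
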